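\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\NP}{\textsc{NP}}
\newcommand{\PP}{\textsc{P}}

\title[Shortest Monotone Paths On Simple Polytopes]{Nearly Quadratic Inapproximability Of Shortest Monotone Paths On Simple Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Black and Steiner proved that it is \NP-hard to compute a shortest monotone path to an optimum of a linear program over a simple polytope. We show that for every $\eps>0$ it is \NP-hard to approximate the length of such a path within a factor $m^{2-\eps}$, where $m$ is the number of inequalities. The same holds for the minimum number of simplex pivots on nondegenerate linear programs. This factor is far larger than the Hirsch bound, so the reduction needs polytopes on which all monotone paths are very long. We construct simple polytopes of dimension at most $m^{\eps}$ on which every pivot rule takes at least $m^{2-\eps}$ pivots.
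\end{abstract}

\maketitle

\section{Introduction}

A natural benchmark for a pivot rule of the simplex method is the smallest number of pivots that any rule could take on the same input. Call a path in the graph of a polytope \textbf{monotone} if each of its edges strictly increases a given linear objective. The \textbf{monotone distance} of a vertex is the least length of a monotone path from it to an optimal vertex. For a nondegenerate linear program the feasible region is a simple polytope whose vertices correspond to the feasible bases, and the benchmark is the monotone distance of the initial vertex.

De Loera, Kafer and Sanit\`a \cite{DKS} asked whether shortest monotone paths on simple polytopes can be found in polynomial time. Black and Steiner \cite{BS} showed that the problem is \NP-hard, and Dorfer \cite{Dorfer} independently obtained hardness for undirected paths. The reduction in \cite{BS} has an additive gap of one, and hardness of approximation is left open there. More is known for degenerate polytopes. Cardinal and Steiner \cite{CS} ruled out every constant factor, and Cardinal, Mann, Suzuki, Suzuki, Tamura and Zhou \cite{CMSSTZ} ruled out a logarithmic factor for monotone paths. Recently, Livanos and Ma \cite{LM} ruled out the factor $m^{1-\eps}$ for undirected distances on perfect matching polytopes with $m$ inequalities.

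All of these factors are sublinear in $m$, and there is a geometric reason. If monotone distances never exceed $f(m)$, then the number $f(m)$ is a trivial $f(m)$-approximation. The counterexamples of Todd \cite{Todd} and Santos \cite{Santos} to the monotone and the ordinary Hirsch conjecture give lower bounds that are only linear in $m$. We go beyond this barrier for the following promise problem.

\medskip
\begin{mdframed}
$(\alpha,\beta)$-\textsc{Gap monotone distance}

\noindent\textbf{Input:} A polytope $\{x\in\R^d : Ax\le b\}$ given by $m$ rational inequalities, a rational linear objective, and a vertex $x_0$.

\noindent\textbf{Decision:} Is the monotone distance of $x_0$ at most $\alpha$, or is it at least $\beta$?
\end{mdframed}
\medskip

\begin{theorem}\label{thm:main}
For every $\eps>0$, $(d,m^{2-\eps})$-\textsc{Gap monotone distance} is \NP-hard on simple polytopes with $d\le m^{\eps}$.
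\end{theorem}

The inequality systems in the reduction are nondegenerate. Applying the theorem with $\eps/3$ therefore gives the following.

\begin{cor}
For every $\eps>0$, it is \NP-hard to approximate the minimum number of pivots from a given feasible basis to an optimal basis within a factor $m^{2-\eps}$, even for nondegenerate linear programs.
\end{cor}

Without simplicity, the short paths can be taken to have constant length.

\begin{theorem}\label{thm:degenerate}
For every $\eps>0$, $(3,m^{2-\eps})$-\textsc{Gap monotone distance} is \NP-hard.
\end{theorem}

Most of the work goes into an unconditional lower bound that applies to all pivot rules at once.

\begin{theorem}\label{thm:long}
For every $\eps>0$ and infinitely many $m$, there is a linear program over a simple polytope of dimension at most $m^{\eps}$, with at most $m$ facets, in which some vertex has monotone distance at least $m^{2-\eps}$.
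\end{theorem}

As in \cite{BS}, the objective need not be generic, and a monotone path may not use an edge on which the objective is constant. This agrees with the simplex method, which does not pivot on a zero reduced cost. Our proofs make essential use of such ties.

The construction has three stages. Section~\ref{sec:layers} is combinatorial and concerns the connected layer families of Eisenbrand, H\"ahnle, Razborov and Rothvo\ss{} \cite{EHRR}. They constructed families of nearly quadratic length. We need, and construct, families whose length exceeds any given polynomial. Section~\ref{sec:release} turns such a family into a linear program with $r=S^{\eps}$ marked inequalities, in which every monotone path must leave a marked inequality at each of $S$ prescribed objective values. Section~\ref{sec:long} attaches to each marked inequality a polygonal chain with $S$ edges, which has to be traversed each time the inequality is left. The chains are reused, so $S^2$ steps are forced with only $O(rS)$ facets. Section~\ref{sec:hard} adds shortcuts that are available exactly when a given formula is satisfiable.

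The idea of pairing a growing family with a shrinking one in Section~\ref{sec:layers} comes from \cite{EHRR}. The analysis in Section~\ref{sec:release} is in the spirit of the deformed products of Amenta and Ziegler \cite{AZ}. Black \cite{Black} recently trapped monotone paths in a narrow normal cone to obtain lattice polytopes whose monotone diameter is exponential in the dimension. The decoys of Section~\ref{sec:release} play a similar role, but we must also keep the number of facets small.

\section{Layer Families}\label{sec:layers}

A \textbf{complex} on a finite set is a nonempty family of subsets, called faces, that is closed under taking subsets. A sequence of complexes $K_1,\dots,K_T$ is \textbf{convex} if $K_i\cap K_k\subseteq K_j$ whenever $i\le j\le k$. It is \textbf{layered} if, in addition, no maximal face of one of the complexes belongs to another. The maximal faces then form a connected layer family in the sense of \cite{EHRR}, except that their sizes may vary.

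\begin{prop}\label{prop:layers}
For every integer $a\ge1$ there is a layered sequence of length $T\ge\omega^a$ on a set of some size $\omega\ge3$.
\end{prop}

We first allow the ground set to be huge and measure faces by their density, that is, by their size divided by the size of the ground set. A convex sequence $K_1,\dots,K_T$ has \textbf{type} $(\mu,\gamma)$ if
\begin{itemize}
\item[(i)] every face has density at most $\mu$,
\item[(ii)] every face of $K_t$ is contained in a face of $K_t$ of density at least $(1-\gamma)\mu$, and
\item[(iii)] every set that lies in two of the complexes has density at most $\gamma\mu$.
\end{itemize}

\begin{lem}\label{lem:step}
Suppose there is a sequence of type $(\mu,\gamma)$ and length $T$. Let $k\ge2$ be an integer with $s:=k\mu\le 1/2000$. Then there is a sequence of type $((1+3s)\mu/4,\ \gamma+5s)$ and length $kT$.
\end{lem}

\begin{proof}
Let $K_1,\dots,K_T$ be the given sequence and $\Omega$ its ground set. For $x\subseteq\Omega^k$ and $p\in\Omega^j$, let $x_p\subseteq\Omega^{k-j}$ be the fibre of $x$ over the prefix $p$. For $0\le j\le k$ define
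\begin{align*}
A_j&=\{x : x_p\ne\emptyset\text{ for at most a $j\mu$ fraction of all }p\in\Omega^j\},\\
D_j&=\{x : x_p\text{ has density at most $\mu$ for every }p\in\Omega^j\}.
\end{align*}
The complexes $A_j$ increase with $j$, and the complexes $D_j$ decrease. Put $H_j=A_j\cap D_j$ and, for $j<k$, $W_j=A_{j+1}\cap D_j$. Then $H_j\cup H_{j+1}\subseteq W_j$, and members of $H_j$ have density at most $s\mu$.

For $j<k$ and $p\in\Omega^j$, let $\bar x_p\subseteq\Omega$ be the projection of $x_p$ to its first coordinate. Let $M_{j,t}$ consist of all $x\in D_j$ such that
\begin{itemize}
\item $\bar x_p\in K_1\cup\dots\cup K_t$ for all but at most a $j\mu$ fraction of the $p\in\Omega^j$, and
\item $\bar x_p\in K_t\cup\dots\cup K_T$ for all but at most a $j\mu$ fraction of the $p\in\Omega^j$.
\end{itemize}
The first condition weakens and the second strengthens as $t$ grows, so $M_{j,1},\dots,M_{j,T}$ is convex. We have $H_j\subseteq M_{j,t}$, and (i) gives $M_{j,t}\subseteq W_j$.

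If $x\in M_{j,t}$, then by convexity $\bar x_p\in K_t$ for at least a $1-2s$ fraction of the $p$. Replace each of these fibres by $y\times\Omega^{k-j-1}$, where $y\supseteq\bar x_p$ is given by (ii). This extends $x$ to a member of $M_{j,t}$ of density at least $(1-2s)(1-\gamma)\mu$. If $x\in M_{j,t}\cap M_{j,t'}$ with $t\ne t'$, then $\bar x_p\in K_t\cap K_{t'}$ for at least a $1-2s$ fraction of the $p$. In that case $x$ has density at most $(\gamma+2s)\mu$.

The new ground set consists of four copies of $\Omega^k$ indexed by $\mathbb Z_4$, and we write its subsets as $x=(x^h)_{h\in\mathbb Z_4}$. For a \emph{phase} $j\in\{0,\dots,k-1\}$, let $j(h)=j$ if $h$ is even and $j(h)=k-1-j$ if $h$ is odd. Let $K'_{j,t}$ consist of all $x$ for which there is a \emph{witness} $g\in\mathbb Z_4$ with
\[
x^g\in M_{j(g),t},\qquad x^{g+1}\in H_{j(g+1)}\cup H_{j(g+1)+1},\qquad x^h\in H_{j(h)}\ \text{ for }h\notin\{g,g+1\}.
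\]
We order these complexes lexicographically by $(j,t)$. Call $x$ \emph{quiet in phase $j$} if $x^h\in H_{j(h)}$ for all $h$ with at most one exception, and an exceptional component lies in $H_{j(h)+1}$. A quiet set belongs to $K'_{j,t}$ for every $t$ and has density at most $s\mu$.

Suppose that $x$ belongs to complexes of two phases $j<j'$. Then $x^h\in W_{j(h)}\cap W_{j'(h)}$ for all $h$. For even $h$ this gives $x^h\in H_i$ for $j<i\le j'$. For odd $h$ it gives $x^h\in H_{i(h)}$ for $j\le i<j'$, and also $x^h\in H_{j'(h)+1}$. So $x$ is quiet in all phases strictly between $j$ and $j'$. It is quiet in phases $j$ and $j'$ as well, because every set $\{g,g+1\}$ contains only one even and only one odd index.

Suppose next that $x$ belongs to two complexes of the same phase, with witnesses $g$ and $g'$. If $g\ne g'$, then $\{g,g+1\}\cap\{g',g'+1\}$ is empty or consists of one of $g+1$ and $g'+1$, so $x$ is quiet. If $g=g'$, then $x$ belongs to all complexes in between by convexity of the $M_{j(g),t}$, and its density is at most $(\gamma+5s)\mu/4$.

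Thus the new sequence is convex. Its faces have density at most $\mu':=(1+3s)\mu/4$, and the bounds above give (iii). Extending the component $x^g$ gives (ii), since $(1-2s)(1-\gamma)\mu/4\ge(1-\gamma-5s)\mu'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:layers}]
Let $k=4^{4a+1}$. Start with a single complex on $2000k$ points whose only nonempty face is one singleton, and apply Lemma~\ref{lem:step} repeatedly. Each application multiplies the length by $k$ and multiplies $\mu$ by a factor between $1/4$ and $1/2$. Hence $\gamma$ never exceeds $1/200$. After enough applications we have a sequence $K_1,\dots,K_T$ of type $(\mu,1/200)$ on a set $\Omega$, where $T\ge\mu^{-4a}$ and $T$ is as large as we wish. Call a subset of $\Omega$ \emph{light} if its density is at most $\mu/200$, and \emph{heavy} if its density is at least $199\mu/200$.

Let $C=\lceil T^{1/(2a)}\rceil$, so that $\mu C\ge T^{1/(4a)}$. Choose an even integer $J$ between $\mu C/20$ and $\mu C/10$. Color the $J$-subsets of $[C]$ with $T$ colors so that, whenever $X\subseteq X'\subseteq[C]$ with $|X|\le J/2$ and $|X'|\ge2J$, every color occurs on a set between $X$ and $X'$. There are at least $2^{J/2}$ sets of size $J$ between $X$ and $X'$. A random coloring therefore fails with probability at most $3^CT\exp(-2^{J/2}/T)<1$.

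Take a forest of $2|\Omega|L+1$ complete $C$-ary trees of height $L$, and give every node a label from $\Omega$. A \emph{plan} is a sequence $(U_1,V_1),\dots,(U_L,V_L)$ of pairs with $U_i$ light and $V_i$ heavy. Given a plan, call all leaves \emph{good}. Call a node of height $i\ge1$ good if at most $J/2$ of its children have labels in $U_i$ and at least $2J$ of its good children have labels in $V_i$. Goodness at height $i$ depends only on the first $i$ pairs. For independent uniform labels, Chernoff's bound and induction on the height show that each node is good with probability at least $1/2$. There are at most $4^{|\Omega|L}$ plans, so we can fix a labeling in which every plan has a good root.

The new ground set is the set of leaves. For a set $x$ of leaves, a leaf is \emph{$x$-full} if it lies in $x$, and any other node is $x$-full if at least $J$ of its children are. For $\mathbf t\in[T]^L$, put $x$ into $\mathcal K_{\mathbf t}$ if there are a plan and a chain $x_0\supseteq x_1\supseteq\dots\supseteq x_L\supseteq x$, where $x_0$ is the set of all leaves, such that for every $i\ge1$
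\begin{itemize}
\item[(a)] the labels of the $x_i$-full nodes of height $i-1$ form a face of $K_{t_i}$,
\item[(b)] each $x_i$-full node of height $i$ has exactly $J$ full children, and they form a set of color $t_i$, and
\item[(c)] every good node of height $i$ is $x_i$-full.
\end{itemize}
Properties (a) and (b) pass from $x_i$ to its subsets.

Chains can be extended as follows. Suppose that a chain and a plan are given up to index $i-1$, and let $x\subseteq x_{i-1}$ have no full node of height $i$. Suppose that the labels of the $x$-full nodes of height $i-1$ form a light face $U_i$ of $K_{t_i}$. Choose a heavy face $V_i\supseteq U_i$ of $K_{t_i}$. For a good node of height $i$, let $X$ be its set of $x$-full children, and let $X'$ consist of $X$ and its good children with labels in $V_i$. Pick a $J$-set of color $t_i$ between $X$ and $X'$. Below each picked child outside $X$, replace $x$ by $x_{i-1}$, which makes that child full. Doing this for all good nodes of height $i$ gives a set $x_i$ with $x\subseteq x_i\subseteq x_{i-1}$ that satisfies (a), (b) and (c). Taking $x=\emptyset$ shows in particular that every $\mathcal K_{\mathbf t}$ is nonempty.

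Order $[T]^L$ lexicographically. Let $\mathbf t<\mathbf u<\mathbf t'$ and $x\in\mathcal K_{\mathbf t}\cap\mathcal K_{\mathbf t'}$, and let $j$ be the first index with $t_j\ne t'_j$. By (b), no node of height $j$ or more is $x$-full. By (a), the labels of the $x$-full nodes of height $j-1$ form a face of $K_{t_j}\cap K_{t'_j}$, and hence a light face of $K_{u_j}$. Keep the chain for $\mathbf t$ up to index $j-1$ and extend it for $i=j,\dots,L$. This shows $x\in\mathcal K_{\mathbf u}$, so the sequence is convex.

A maximal face of $\mathcal K_{\mathbf t}$ is the last set of a chain. It has a full root by (c), and hence a full node of every height. By (b) it determines $\mathbf t$, so the sequence is layered. Its length is $T^L$ and its ground set has size $(2|\Omega|L+1)C^L$. Since $C^a<T$, a large $L$ proves the proposition.
\end{proof}

\section{Forcing Releases}\label{sec:release}

Fix a layered sequence $K_1,\dots,K_T$ on $[\omega]$ with $T\ge\omega\ge3$. We treat $\omega$ and $T$ as constants. Let $L\ge1$, $r=\omega^L$ and $S=T^L$.

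\begin{prop}\label{prop:release}
In time polynomial in $S$ one can construct a polytope $B'$ with $O(r)$ variables and $O(rS)$ inequalities, a linear objective $c$, a vertex $x_0$, nonnegative affine functions $s_1,\dots,s_r$ on $B'$ that are positive at $x_0$, and numbers $c_1,\dots,c_S$ with $c_{j+1}\ge c_j+1/2$, such that the following holds. For each $j$, every monotone path from $x_0$ to an optimum has a vertex of value $c_j$ whose two neighbors on the path have values outside $[c_j-1/10,c_j+1/10]$. The functions $s_g$ that vanish on the edge leaving this vertex form a proper subset of those that vanish on the edge entering it.
\end{prop}

From now on, small and large parameters are chosen one after another, each in terms of the data fixed before it. For a small parameter $\eta$, the notation $O(\eta)$ hides a factor that depends on those data. Every such factor is bounded through Cramer's rule, so each parameter can be taken to be a power of two whose exponent is polynomial in the encoding length of the earlier data \cite{Schrijver}. The number of successive choices does not depend on $L$. Hence all constructions take polynomial time.

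A \textbf{slice} of a polytope is its intersection with a level set of a specified linear function. We often use that a point of an edge on which this function is not constant is a vertex of its slice.

Let $F_t$ be the family of maximal faces of $K_t$. Put $P=2T+2$, and let $G_0,\dots,G_P$ be the list
\[
\{\emptyset\},\ F_1,\ F_1,\ F_2,\ F_2,\ \dots,\ F_T,\ F_T,\ \{\emptyset\},\ \{\emptyset\}.
\]
If $i<j<k$, $U\in G_i$ and $V\in G_k$, then some $W\in G_j$ contains $U\cap V$.

Our building block is a \textbf{gate}, a polytope in variables $x=(x_0,\dots,x_\omega)$ and a time $\tau$ that runs through this list $R$ times. The intervals $[k,k+1]$ are its \emph{steps}, and the intervals $[jP,(j+1)P]$ for $0\le j<R$ are its \emph{runs}. The step starting at $k=jP+2t-1$, where $t\in[T]$, is called \emph{idle}. Slices are taken with respect to $\tau$. The \emph{height} of a point is $\sigma(x)=\frac1{2\omega}\sum_g x_g$, and its \emph{excess} is its height minus the least height in its slice.

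\begin{lem}\label{lem:gate}
For every $R$ one can construct a polytope $\Gamma\subseteq\R^{\omega+1}\times[0,RP]$ with $O(R)$ inequalities, and nonnegative affine functions $x^{(j)}_g$ on $\Gamma$ for $0\le j<R$ and $g\in[\omega]$. For each step there is a nonempty set of line segments of excess zero that span the step, called tracks, and the following hold.
\begin{itemize}
\item[(a)] For an integer $k$ and $0<\alpha<1$, the vertices of the slice at time $k+\alpha$ with excess less than $1-\alpha$ are exactly the points of the tracks at that time.
\item[(b)] For an idle step $k=jP+2t-1$ and $U\in F_t$, let $\psi_{k,U}=\sum_{g\in U}x^{(j)}_g$. On each track of an idle step $k$, exactly one of the functions $\psi_{k,U}$ vanishes. In all other cases $\psi_{k,U}$ is positive in the relative interior of a track.
\item[(c)] At each of the times $0$ and $RP$ there is a unique point of excess zero, and all $x^{(j)}_g$ are positive there.
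\end{itemize}
\end{lem}

\begin{proof}
For $U\subseteq[\omega]$ let $v_U$ have coordinate $0$ equal to $\omega+|U|$, the coordinates in $U$ equal to $0$, and all other coordinates equal to $1$. Then $\sigma(v_U)=1$, and $v_W\le v_U+v_V$ whenever $W\supseteq U\cap V$. Write $\e=v_\emptyset$. With $\kappa_k=2k+2$ and $\lambda=2\kappa_P$, define
\[
Y_k=\lambda^k\operatorname{conv}\bigl(\{v_U:U\in G_k\}\cup\{\kappa_kv_V:V\in G_i,\ i>k\}\bigr)+\R_{\ge0}^{\omega+1}\qquad(0\le k\le P).
\]
We call the generators of the second kind \emph{decoys}. Put $Y(k+\alpha)=(1-\alpha)Y_k+\alpha Y_{k+1}$ for $0\le\alpha\le1$, and $Y(\tau)=Y_0$ for $\tau\le0$. On $[P-1,P]$ the set $Y(\tau)$ is an orthant whose apex is a multiple of $\e$. For $\tau\ge P$ we let this apex continue to move linearly. We have $Y_{k+1}\subseteq2Y_k$, so for every $w\ge0$ the minimum of $w^\top x$ over $Y(\tau)$ is a convex function of $\tau$. Hence $\{(x,\tau):x\in Y(\tau)\}$ is a polyhedron, and it has constant size.

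For $0<\alpha<1$, the vertices of $Y(k+\alpha)$ are the points $(1-\alpha)y+\alpha y'$, where $y\in Y_k$ and $y'\in Y_{k+1}$ are the unique minimizers of a common vector $w>0$. If $y$ is a decoy, the excess of this vertex is at least $1-\alpha$. Otherwise $y=\lambda^kv_U$ with $U\in G_k$, and we claim that $y'$ is not a decoy either. Suppose that $y'=\lambda^{k+1}\kappa_{k+1}v_V$ with $V\in G_i$ and $i>k+1$. Choose $W\in G_{k+1}$ containing $U\cap V$. Minimality of $y$ gives $w^\top v_U\le\kappa_kw^\top v_V$, so
\[
w^\top v_W\le(\kappa_k+1)\,w^\top v_V<\kappa_{k+1}w^\top v_V.
\]
This contradicts the minimality of $y'$. Thus $y'=\lambda^{k+1}v_{U'}$ with $U'\in G_{k+1}$. The segments from $(y,k)$ to $(y',k+1)$ obtained in this way are the tracks of a single run. In an idle step, $U$ and $U'$ both uniquely minimize $w^\top v_U$ over the same family, so $U=U'$. In the interior of a track, the zero coordinates are those in $U\cap U'$. Since the sequence is layered, $U\cap U'$ contains a member of some $F_t$ only if the step is idle, and then only the member $U$ of that step's family.

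To perform $R$ runs in the same variables, put $q=\lambda^P$ and $\Delta_j=(j+1)P-\tau$. Define affine functions of $(x,\tau)$ by $x^{(0)}=x$ and
\[
h_j=\sigma(x^{(j)}),\qquad h_{j+1}=1+\tfrac12(h_j-q)+2q\Delta_j,\qquad x^{(j+1)}=x^{(j)}+(h_{j+1}-h_j)\,\e .
\]
We impose $0\le\tau\le RP$ and $x^{(j)}\in Y(\tau-jP)$ for all $j<R$. Let $\tau$ lie in run $i$, and let $x^{(i)}\in Y(\tau-iP)$.

\emph{The earlier constraints are implied.} Every $y\in Y_0$ satisfies $y+(\sigma(y)-2)\e\ge0$, as one checks on the generators. If $j<i$ and $x^{(j+1)}\in Y_0$, then $\Delta_j\le0$ and
\[
x^{(j)}=x^{(j+1)}+(h_{j+1}-2+q-4q\Delta_j)\e\ \ge\ q(1+4|\Delta_j|)\e .
\]
So $x^{(j)}$ is positive and lies in $Y(\tau-jP)\subseteq Y_0$. Downward induction covers all $j<i$.

\emph{The later constraints are slack at small excess.} Suppose that $\Delta_i>0$ and that $h_i$ exceeds its minimum over $Y(\tau-iP)$ by at most $\Delta_i$. Then $h_i\le q+\Delta_i$. Also $x^{(i)}\ge q(1-\Delta_i)\e$, which is trivial for $\Delta_i\ge1$ and follows from the position of the apex otherwise. Therefore
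\[
x^{(i+1)}\ge\bigl(1+(q-\tfrac12)\Delta_i\bigr)\e>\e\qquad\text{and}\qquad h_{i+1}\le q+4q\Delta_i.
\]
If $j>i$ and $h_j\le q+4q\Delta_{j-1}$, then $h_{j+1}-h_j\ge1-q+2qP>0$ and $h_{j+1}\le q+4q\Delta_j$. Hence for all $j>i$ we have $x^{(j)}>\e$, and $x^{(j)}$ lies in the interior of $Y(\tau-jP)=Y_0$.

At a fixed time, $\sigma(x)$ equals $2^ih_i$ plus a constant. So the tracks of $Y$, read in the coordinates $x^{(i)}$, have properties (a) and (b) in run $i$, and (c) follows as well. Finally we bound the height from above by one more than its maximum over all tracks. This makes $\Gamma$ a polytope and does not affect points of excess less than $1$.
\end{proof}

We now arrange gates in a complete $\omega$-ary tree with $r$ leaves. The inner nodes have levels $1,\dots,L$, and the root has level $L$. All gates share a time $\tau\in[0,P^L]$. A node of level $\ell$ carries a gate with $P^{\ell-1}$ runs, in its own variables, whose time is $\tau/P^{L-\ell}$. Thus step $k$ of a gate coincides with run $k$ of its parent. If $v$ is the $g$-th child of the gate $p$, we add the \emph{links}
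\[
\psi^{\,v}_{k,U}\ \ge\ \eta_1\,x^{p,(k)}_g
\]
for all idle steps $k$ of $v$ and all sets $U$ of the corresponding family. Superscripts name the gate. The $g$-th leaf below a gate $v$ of level $1$ receives the function $x^{v,(0)}_g$, and these functions are $s_1,\dots,s_r$.

Call the resulting polytope $B$. It has $O(r)$ variables. It has $O(P^L)$ inequalities because $P\ge2\omega$, and $P^L\le rS$. The objective is
\[
c=\tau-\Lambda\sum_v\sigma(x^v)=\varphi(\tau)-\Lambda E,
\]
where $E$ is the total excess of all gates and $\varphi$ is piecewise linear. We choose $\Lambda>0$ so small that all slopes of $\varphi$ lie in $[1/2,1]$. Then we choose $0<\delta<1/100$ with $8\delta/\Lambda<P^{-L}$, and then a sufficiently small $\eta_1>0$. By Lemma~\ref{lem:gate}(c), $B$ has a unique point with $E=0$ at each of the times $0$ and $P^L$. The first is the vertex $x_0$, and the second is the unique optimum.

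\begin{lem}\label{lem:tracks}
Let $0\le k<P^L$ be an integer. Every monotone path in $B$ from $x_0$ to the optimum has an edge that passes through all times in $[k+\delta,k+1-\delta]$. At these times, each gate $v$ on this edge is at
\begin{equation}\label{eq:section}
\pi_v(\tau)+\eta_1\,x^{p,(j)}_g\,u_v .
\end{equation}
Here $\pi_v$ is a track of $v$, the gate $v$ is the $g$-th child of $p$, and $j$ is the current step of $v$. The vector $u_v$ is constant and is bounded independently of $\eta_1$. The second term is absent if $v$ is the root or its current step is not idle.
\end{lem}

\begin{proof}
We use induction on $k$. We may assume that the path contains a point with $k-\delta\le\tau\le k$ and $E\le\delta$, which for $k=0$ is $x_0$. Let $z$ be the first later point with $\tau=k+\delta$. Since $c$ has not decreased, $E\le\delta+2\delta/\Lambda\le3\delta/\Lambda$ at $z$. Moreover, $z$ is a vertex of its slice.

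Let $B_\ell$ be the system consisting of the gates of level at least $\ell$ and the links between them. Suppose that $z$ projects to a vertex of the slice of $B_\ell$, as it does for $\ell=1$. Then each gate $v$ of level $\ell$ is at a vertex of its own slice cut by the links to its parent. These links arise from valid inequalities by moving the right-hand sides by $O(\eta_1)$. So $v$ is within $O(\eta_1)$ of a vertex of its own slice. That vertex has excess less than $4\delta/\Lambda<P^{-L}/2$, so by Lemma~\ref{lem:gate}(a) it lies on a track $\pi_v$.

By Lemma~\ref{lem:gate}(b), at most one link of $v$ to its parent can be tight near this point, and none can if the step is not idle. Locally the slice is thus a cone with apex $\pi_v(\tau)$, cut by at most one inequality $\psi\ge\eta_1x^{p,(j)}_g$, where $\psi$ vanishes at the apex. Hence the position of $v$ has the form \eqref{eq:section}, where $u_v$ spans an extreme ray of the cone along which $\psi$ grows at rate one. If $x^{p,(j)}_g=0$, we take any such ray. One exists because adding a small positive vector to $\pi_v(\tau)$ stays in the slice.

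Formula \eqref{eq:section} gives a feasible position of $v$ for every feasible position of its parent and every $\tau\in[k+\delta/2,k+1-\delta/2]$. Indeed, the inequalities of the gate that vanish on the track are satisfied by the choice of $u_v$, and the one relevant link holds with equality. All other inequalities of the gate, and all other links to its parent, have slack bounded below independently of $\eta_1$. The formula is affine in the position of the parent. It follows that $z$ projects to a vertex of the slice of $B_{\ell+1}$, and we can continue with the next level.

Now apply \eqref{eq:section} from the root downwards and let $\tau$ vary. This gives a segment in $B$ with $z$ in its relative interior. The edge of the path through $z$ must contain this segment. On the segment $E=O(\eta_1)$, so $E\le\delta$ at time $k+1-\delta$. This completes the induction.
\end{proof}

We will twice add constraints that matter only very close to certain faces. The next lemma shows that this creates no new routes. Call an edge \textbf{level} if the objective is constant on it.

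\begin{lem}\label{lem:shadow}
Let $X$ be a polytope in variables $x$, with a linear objective $c$ and a finite set $\mathcal S$ of nonnegative affine functions. Let $Q$ arise from $X$ by adding variables $y$ and inequalities that depend on $x$ only through $c(x)$ and at most one $s\in\mathcal S$. Suppose that an added inequality involving $s$ is tight on $Q$ only where $s(x)\le\eta$. Take a path in $Q$ that is monotone for an objective depending only on $c(x)$ and $y$, and let $\gamma$ be its projection to $X$. Suppose that $\gamma$ starts at a vertex. For sufficiently small $\eta$, with constants depending only on $X$, $c$ and $\mathcal S$, the following hold.
\begin{itemize}
\item[(a)] The curve $\gamma$ stays within $O(\eta)$ of the union of the vertices and the non-level edges of $X$.
\item[(b)] If $c$ is nondecreasing along $\gamma$ outside the balls of radius $\sqrt\eta$ around the vertices of $X$, then $\gamma$ stays within $O(\sqrt\eta)$ of a monotone path of $X$ with the same starting point.
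\end{itemize}
\end{lem}

\begin{proof}
Consider an edge of the path. Let $\mathcal J$ consist of the slacks of the inequalities of $X$ that are tight on it, together with the functions $s$ that occur in added inequalities tight on it. Suppose that a nonzero vector $u$ is annihilated by $c$ and by the linear parts of all members of $\mathcal J$. Then $(u,0)$ is the direction of the edge, so the edge is level, which is impossible. Hence the face of $X$ on which all members of $\mathcal J$ vanish is empty, a vertex, or a non-level edge. The sum of the members of $\mathcal J$ is $O(\eta)$ on our edge, and it is bounded away from zero at the vertices of $X$ outside this face. Writing $x$ as a convex combination of vertices gives (a).

Outside the balls, the $O(\eta)$-neighborhoods of distinct edges are disjoint. So each part of $\gamma$ outside the balls follows a single edge, with $c$ nondecreasing. Such a part either stays within $O(\sqrt\eta)$ of the vertex it started from, or it runs upwards along the edge. This gives (b).
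\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:release}]
Call $k$ \emph{special} if all gates are in idle steps during $[k,k+1]$. This means that each of the $L$ digits of $k$ in base $P$ lies in $\{1,3,\dots,2T-1\}$, so there are $S$ special integers $k_1<\dots<k_S$. Put $c_j=\varphi(k_j+1/2)$, and let $\Psi_j$ be the set of functions $\psi_{k_j,U}$ of the root. Obtain $B'$ from $B$ by adding
\[
\psi\ge\eta_2\,(c-c_j)\qquad(j\in[S],\ \psi\in\Psi_j)
\]
for a sufficiently small $\eta_2>0$. This affects neither $x_0$ nor the optimum. By Lemma~\ref{lem:shadow}, a monotone path in $B'$ from $x_0$ to the optimum stays arbitrarily close to such a path in $B$. Fix $j$, and let $e$ be the edge of the latter path that Lemma~\ref{lem:tracks} provides for $k_j$. It covers all objective values in $[c_j-1/8,c_j+1/8]$.

Call the root \emph{active}. Call the $g$-th child of an active gate active if $g$ lies in the set $U$ that belongs to the track of that gate. By \eqref{eq:section} and induction, active gates lie exactly on their tracks, so $s_g$ vanishes on $e$ for every active leaf $g$. Let $\psi\in\Psi_j$ be the function that vanishes on the track of the root. Adding up links along the tree of active nodes gives
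\begin{equation}\label{eq:sum}
\sum_{g\text{ active leaf}}s_g\ \ge\ \eta_1^{L-1}\psi\qquad\text{on }B.
\end{equation}

Consider the part of $e$ with values in $[c_j-1/9,c_j+1/9]$. By Lemma~\ref{lem:gate}(b), the only inequalities of $B'$ that can be tight near it are those of $B$ that vanish on $e$, together with $\psi\ge\eta_2(c-c_j)$. All of them are tight at the point $z\in e$ of value $c_j$. So in this region $B'$ agrees with a cone with apex $z$, and $e$ is its only edge below $c_j$. The path therefore arrives at $z$ along $e$ and leaves along an edge that extends beyond the value $c_j+1/10$. On that edge $\psi$ becomes positive, so by \eqref{eq:sum} some $s_g$ that vanishes on $e$ becomes positive. Finally, a function $s_g$ that vanishes at $z$ vanishes on $e$, because $z$ lies in the relative interior of $e$.
\end{proof}

\section{Long Paths}\label{sec:long}

We use the usual lexicographic perturbation; see \cite{Schrijver}. Let $Q\subseteq\R^d$ be a nonempty polytope given by inequalities. Let $Q^*$ be obtained by adding $\zeta^i$ to the right-hand side of the $i$-th inequality, for a sufficiently small $\zeta>0$. Then $Q^*$ is simple, its inequality system is nondegenerate, and each of its feasible bases is feasible for $Q$. This maps the vertices of $Q^*$ onto those of $Q$, sends optimal vertices to optimal vertices, and allows a preimage of a given vertex to be computed in polynomial time. An edge of $Q^*$ is mapped to a vertex, or to an edge with the same direction. In the second case, the $d-1$ inequalities that are tight on the edge of $Q^*$ also define the line through its image, and we call them the \textbf{defining set} of the image. In particular, monotone paths of $Q^*$ map to monotone paths of $Q$ of at most the same length.

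\begin{prop}\label{prop:long}
For every integer $a\ge1$ there is an integer $T\ge3$ with the following property. Given $L\ge1$, one can construct in time polynomial in $S=T^L$ a nondegenerate linear program over a simple polytope, and a vertex of monotone distance at least $S^2$. The polytope has dimension $O(S^{1/a})$ and is given by at least $S$ and at most $O(S^{1+1/a})$ inequalities.
\end{prop}

\begin{proof}
Take the sequence of Proposition~\ref{prop:layers}, so that $r\le S^{1/a}$, and apply Proposition~\ref{prop:release}. We extend $B'$ by three variables $(\theta_g,z_g,w_g)$ for each $g\in[r]$, which we call \emph{gadget} $g$.

For $i\in[S]$, let $\ell_i$ be the affine function that agrees with $(\theta^2-\theta)/2$ at $(i-1)/S$ and $i/S$. These functions have slopes in $(-1,1)$, and on $[0,1]$ their maximum lies in $[-1,0]$. The \emph{tolls} of gadget $g$ are the inequalities
\[
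z_g+s_g/\eta_4\ \ge\ \ell_i(\theta_g)\qquad(i\in[S]).
\]

Each gadget also has an \emph{anchor} $p_g(c)\in\R^2$, a continuous piecewise linear function of $c$ that starts at $(0,0)$. For every $j$, divide the interval $I_j^-=[c_j-1/20,c_j-1/40]$ into $r$ equal slots. During the $g$-th slot, $p_g$ moves from $(0,0)$ through $(0,-D)$ and $(1,-D)$ to $(1,0)$, where $D$ is a large parameter. During $I_j^+=[c_j+1/40,c_j+1/20]$, all anchors move straight back to $(0,0)$. At all other values of $c$ the anchors rest. With $a_1=(0,1)$, $a_2=(2,-1)$ and $a_3=(-2,-1)$, we impose
\begin{equation}\label{eq:anchor}
w_g\ \ge\ \phi_g(c)+\bigl\langle a_k,(\theta_g,z_g)-p_g(c)\bigr\rangle\quad(k=1,2,3),\qquad\quad w_g\le W.
\end{equation}
Here $\phi_g(c)$ is a large multiple of $\sum_b\max(0,c-b)$, where $b$ ranges over the breakpoints of $p_g$. The multiple is chosen so that the three functions $\phi_g-\langle a_k,p_g\rangle$ are convex. For each $k$, the constraint in \eqref{eq:anchor} is then equivalent to $O(S)$ linear inequalities, which we call \emph{anchor inequalities of type $k$}. They imply
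\[
\|(\theta_g,z_g)-p_g(c)\|_\infty\le w_g-\phi_g(c)\le W.
\]
If inequalities of all three types are tight, then $(\theta_g,z_g)=p_g(c)$.

Let $Q$ be the resulting polytope, with objective $c-\eta_3\sum_gw_g$. It has $O(r)$ variables and $\Theta(rS)$ inequalities. The parameters are chosen in the order $D$, $\phi_g$, $\eta_3$, $W$, $\eta_4$. We require $\eta_3\sum_g\phi_g\le1/20$ on $B'$. Then optimal points have $c>c_S+1/20$. The initial vertex lies over $x_0$, with every gadget at its anchor and $w_g=\phi_g(c)$. We choose $W$ so large that every point with some $w_g=W$ has a smaller objective value than the initial vertex. A toll can be tight only where $s_g\le\eta:=\eta_4(2W+D+2)$, and we make $\eta$ as small as needed through the choice of $\eta_4$.

Consider a monotone path in $Q^*$ from a preimage of the initial vertex to an optimum. Let $\Pi$ be its image in $Q$. The inequalities $w_g\le W$ are never tight on $\Pi$.

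\medskip\noindent\textbf{Claim 1.} \emph{The projection of $\Pi$ to $B'$ stays within $O(\sqrt\eta)$ of a monotone path $\pi$ from $x_0$. It passes through each interval $I_j^\pm$ exactly once, with $c$ nondecreasing.}

We check the hypothesis of Lemma~\ref{lem:shadow}(b). At a point outside the balls, the projection is within $O(\eta)$ of a non-level edge $e$ of $B'$. Every inequality of $B'$ that is tight at this point is tight on $e$, and every $s_g$ with a tight toll vanishes on $e$. Let $u$ be the direction of $e$ with $c(u)=1$. Write the $x$-part of the direction of the current edge of $\Pi$ as $\dot c\,u+\eta_4\xi$ with $c(\xi)=0$. In terms of $\dot c$, $\xi$ and the changes of the gadget variables, the tight inequalities form a homogeneous linear system with a one-dimensional solution space. Its coefficients do not depend on $\eta_3$, $W$ or $\eta_4$. Hence either $\dot c=0$ or $|\sum_g\dot w_g|\le K|\dot c|$, where $K$ does not depend on these three parameters. We require $\eta_3<1/K$. Since the edge is improving, it follows that $\dot c\ge0$. So Lemma~\ref{lem:shadow} yields $\pi$, which we extend to an optimum. By Proposition~\ref{prop:release}, the vertices of $\pi$ have values well away from the intervals $I_j^\pm$. The claim follows.

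\medskip
Call an edge of $\Pi$ \emph{paying} for $g$ if its defining set contains a toll of $g$. Call it \emph{anchored} for $g$ if it is not paying and its defining set contains anchor inequalities of $g$ of all three types.

\medskip\noindent\textbf{Claim 2.} \emph{If $c$ or $\theta_g$ is not constant on an edge of $\Pi$, then the edge is paying or anchored for $g$.}

On any other edge, some nonzero direction in the variables $(\theta_g,z_g,w_g)$ alone preserves the defining set. This must be the direction of the edge, so $c$ is constant and exactly two types occur. Types $2$ and $3$ leave $\theta_g$ constant. The other two pairs give the directions $(\pm1,1,1)$. Moving in either of these directions decreases no slack except that of $w_g\le W$. So one end of the edge would have $w_g=W$, a contradiction.

\medskip
Let $e_j^-$ and $e_j^+$ be the edges of $\pi$ that enter and leave its vertex of value $c_j$.

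\medskip\noindent\textbf{Claim 3.} \emph{If $s_g$ vanishes on $e_j^-$, then $\theta_g$ does not increase on an anchored edge while $c\in I_j^-$.}

Otherwise there is an anchored edge with $c$ nonconstant that contains a point with $z_g=-D$ and $\theta_g\in[0,1]$, at a value $c=c^*$ in the $g$-th slot. Write the $x$-part of this point as $x^*+\eta_4\xi$, where $x^*$ is the point of $e_j^-$ of value $c^*$. The defining set and the equation $c=c^*$ determine the point. Exactly three of these equations involve gadget $g$, and they involve neither $\xi$ nor any other gadget. The remaining equations therefore determine $\xi$ and the other gadgets.

Express the remaining equations in the variables $\xi$, $\theta_h$, $z_h$ and $w_h-\phi_h(c^*)$ for $h\ne g$. As in Claim~1, the inequalities of $B'$ among them are tight on $e_j^-$, and $s_h$ vanishes on $e_j^-$ if a toll of $h$ is among them. The other anchors rest at $(0,0)$ or $(1,0)$. So all coefficients and right-hand sides come from a finite set that depends only on $B'$, the functions $s_h$, $c$ and $S$. By Cramer's rule, $s_g/\eta_4\le K'$ at our point, where $K'$ does not depend on $D$ or on any later parameter. With $D=K'+2$ the tolls of $g$ are violated. This proves the claim.

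\medskip
Fix $j$. By Proposition~\ref{prop:release}, some $s_g$ vanishes on $e_j^-$ but not on $e_j^+$. Let $i<j$ be the largest index such that $s_g$ does not vanish on $e_i^+$. While $c\in I_i^+\cup I_j^+$, we have $s_g>\eta$, so no toll of $g$ is tight. By Claim~2, gadget $g$ is at its anchor whenever $c$ increases within these intervals. Hence $\theta_g=0$ when $\Pi$ reaches the upper end of $I_i^+$, and $\theta_g=1$ when $\Pi$ starts to rise through $I_j^+$. Let $\Pi_j$ be the part of $\Pi$ between these two moments. If there is no such index $i$, put $i=0$ and let $\Pi_j$ begin at the initial vertex, where again $\theta_g=0$ and no toll is tight.

For $i<i'<j$ the function $s_g$ vanishes on $e_{i'}^+$, and hence also on $e_{i'}^-$. It vanishes on $e_j^-$ as well. The first coordinate of $p_g$ increases only within the intervals $I_{i'}^-$, and $c$ never decreases where the anchors move. By Claims~2 and~3, on $\Pi_j$ the variable $\theta_g$ therefore increases only along paying edges. For each $k\in[S]$, it passes the value $(k-1/2)/S$ on such an edge, and there only the $k$-th toll of $g$ can be tight. No toll of $g$ is tight at either end of $\Pi_j$. Thus all $S$ tolls of $g$ become tight during the corresponding part of the path in $Q^*$.

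The parts $\Pi_j$ that belong to the same gadget are disjoint, and different gadgets have different tolls. So there are at least $S^2$ occasions on which a toll becomes tight. Each step in $Q^*$ makes exactly one new inequality tight, so the path has at least $S^2$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Apply Proposition~\ref{prop:long} with $a>2/\eps$ and all sufficiently large $L$, and let $m$ be the number of inequalities.
\end{proof}

\section{Shortest Paths}\label{sec:hard}

We reduce from \textsc{3-Sat}. Let the formula have at most $n$ variables and at most $n$ clauses. Fix an integer $a>4/\eps$. Apply Proposition~\ref{prop:long} with the least $L$ such that $S\ge n^a$, so that $S$ is polynomial in $n$. Call the polytope $H$, its dimension $d_0$ and its objective $t$.

Choose an improving edge $e$ at the initial vertex of $H$. Rescale $t$ affinely so that the relative interior of $e$ contains points of all values in $[-1,1]$. Let $y_1,\dots,y_{d_0-1}$ be the slacks of the inequalities that are tight on $e$. We use $(y,t)$ as coordinates. Choose $t^*$ below the optimal value of $H$ and above the values of all non-optimal vertices, so that $t^*>1$. Choose $\gamma\in\R^{d_0-1}_{>0}$ such that $((t^*-1)\gamma,t^*)$ is an interior point of $H$, and put $M=4t^*\max_k\gamma_k$.

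The polytope $Z$ has a variable $t$, a variable $u_\ell$ for each literal $\ell$, and a vector $y^C\in\R^{d_0-1}$ for each clause $C$. Its constraints are
\begin{gather*}
-1\le t\le t^*,\qquad 0\le u_\ell\le2t^*,\qquad u_\ell+u_{\bar\ell}\ge t,\qquad (y^C,t)\in H,\\
y^C_k\ \ge\ (t-1)\gamma_k-Mu_\ell\qquad(\ell\in C,\ k\in[d_0-1]).
\end{gather*}
We call the inequalities in the second line \emph{shortcuts}. Since $y^C\ge0$, a shortcut can be tight only if $t\ge1$ and $u_\ell\le1/4$. The objective is $t$. The initial vertex has $t=-1$ and all other variables zero. It is nondegenerate, so it has a unique preimage in $Z^*$. Let $d$ be the number of variables of $Z$.

\begin{lem}\label{lem:yes}
If the formula is satisfiable, then the initial vertex has monotone distance at most $3$ in $Z$ and at most $d$ in $Z^*$.
\end{lem}

\begin{proof}
Fix a satisfying assignment. For $t\in[-1,t^*]$, put $u_\ell=0$ for true literals, $u_\ell=\max(0,t)$ for false literals, and $y^C=\max(0,t-1)\gamma$ for all clauses. These points lie in $Z$. Each is a vertex of its slice, because for $t\ge1$ the shortcuts of a true literal in $C$ determine $y^C$. So they form a monotone path with three edges. Along this path the upper bounds on the $u_\ell$ are slack, and so are all inequalities of $H$ other than $y\ge0$.

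In $Z^*$, let $t$ run between its perturbed bounds. Keep each true literal at its perturbed lower bound. Set each false literal, and then each $y^C_k$, to the largest of its perturbed lower bounds. The inequalities that were slack above remain slack, so this is again a monotone path to an optimum. Each false literal changes its tight inequality once. The shortcuts of false literals stay slack, and those of true literals have the same slope in $t$. So each $y^C_k$ also changes its tight inequality once. The path therefore has at most $d$ edges.
\end{proof}

\begin{lem}\label{lem:no}
If the formula is unsatisfiable, then the initial vertex has monotone distance at least $S^2$ in both $Z$ and $Z^*$.
\end{lem}

\begin{proof}
It suffices to consider a monotone path in $Z$. Each of its points is a vertex of its slice. Suppose that $t\ge1$ and that $u_\ell,u_{\bar\ell}>1/4$. Then no shortcut involving these two variables is tight. So $(u_\ell,u_{\bar\ell})$ is a vertex of the polygon defined by their remaining constraints, which forces $u_\ell=u_{\bar\ell}=2t^*$. Thus, for $t\ge1$, this pair lies in one of the three disjoint closed sets
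\[
\{u_\ell\le\tfrac14,\ u_{\bar\ell}\ge\tfrac34\},\qquad\{u_\ell\ge\tfrac34,\ u_{\bar\ell}\le\tfrac14\},\qquad\{(2t^*,2t^*)\}.
\]
By continuity it stays in the same set. Hence the literals that ever satisfy $u_\ell\le1/4$ at a time $t\ge1$ can all be made true by one assignment. Since the formula is unsatisfiable, some clause $C$ contains none of them.

The shortcuts of $C$ are never tight. Therefore $y^C$ is always a vertex of the slice of $H$ at value $t$. The curve $(y^C,t)$ thus runs monotonically in the graph of $H$, from the edge $e$ to an edge that ends in an optimal vertex. Each edge of our path maps into a single edge of $H$. By Proposition~\ref{prop:long}, the path has at least $S^2$ edges.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:degenerate}]
Both $Z$ and $Z^*$ can be constructed in polynomial time. Since $n\le S^{1/a}$, they have $d=O(S^{2/a})$ variables, and their number $m$ of inequalities satisfies $S\le m=O(S^{1+2/a})$. As $a>4/\eps$, for large $n$ we obtain $d\le m^\eps$ and $S^2\ge m^{2-\eps}$. Lemmas~\ref{lem:yes} and~\ref{lem:no} give Theorem~\ref{thm:main} for $Z^*$ and Theorem~\ref{thm:degenerate} for $Z$.
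\end{proof}

\section{Conclusion}

The strongest statement one could hope for is that monotone distance is \NP-hard to approximate within every polynomial factor. We do not prove this. A gap of that size would require superpolynomial monotone distances, and so it would rule out a polynomial simplex method unconditionally. The known upper bounds are quasi-polynomial \cite{Kalai}. Proposition~\ref{prop:layers} shows that the layer families are not what limits our method. The exponent two arises because each forced release uses new inequalities, and each traversal is at most as long as one polygonal chain. Going further seems to require a gadget whose cost exceeds its number of facets and that can still be reused.

Our argument also depends on ties. Once level edges become usable, a path may leave a marked inequality while the corresponding anchor moves, and the proof of Proposition~\ref{prop:long} breaks down. We leave open whether Theorem~\ref{thm:main} has an analogue for generic objectives or for undirected paths. In the generic case, a ratio above $m$ needs a new kind of example. With a unique optimum, a path of length $k$ lies in a face of dimension at most $k$ that can be computed in advance, and our reduction avoids this by having many optimal vertices.

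\end{document}
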